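\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wM}{\widetilde M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sech}{\operatorname{sech}}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{propC}{Proposition C}
\newtheorem*{propD}{Proposition D}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
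\newtheorem{question}{Question}

\title[Conformal length and the Yamabe constant]{Conformal Length and the Yamabe Constant of Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conformal capacity assigns a length to each loop of infinite order in a closed 3-manifold with a conformal structure. We prove that a positive Yamabe constant never exceeds that of the product $S^2\times S^1$ whose circle has this length, with equality only for Hopf manifolds. We then extend the Schoen--Yau bound for the dimension of a limit set to conformal classes which need not be conformally flat. If the Yamabe constant is non-negative and the fundamental group is not virtually abelian, then the conformal length spectrum has growth rate at most $1/2$. Equality holds exactly for the conformally flat classes with vanishing Yamabe constant.
\end{abstract}

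\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a closed, connected, orientable Riemannian 3-manifold with scalar curvature $R$. Its Yamabe constant is
\[
Y(M,[g])=\inf_{u\neq 0}\frac{E(u)}{\|u\|_{L^6}^2},\qquad E(u)=\int 8|\nabla u|^2+Ru^2\,dv .
\]
By the work of Aubin \cite{Aub} and Schoen \cite{Sch84}, the infimum is attained and is at most $Y(S^3)=6(2\pi^2)^{2/3}$. One would like to know how much the fundamental group lowers this bound. Elements of finite order lower it by a definite amount. This was discovered by Bray and Neves \cite{BN} and extended by Akutagawa and Neves \cite{AN}. The sharp bound for lens spaces was found recently \cite{Lor,MWYZ}.

Elements of infinite order behave differently. For $L>0$ and $\rho\in SO(3)$, the \emph{Hopf manifold} $H_{L,\rho}$ is the quotient of the unit cylinder $S^2\times\R$ by $(x,t)\mapsto(\rho x,t+L)$. The symmetry theorem of Caffarelli-Gidas-Spruck \cite{CGS} shows that its Yamabe minimizers depend only on $t$. Its Yamabe constant is therefore
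\begin{equation}\label{eq:model}
\cY(L)=(4\pi)^{2/3}\inf_{F\colon \R/L\Z\to\R}\frac{\int_0^L 8(F')^2+2F^2\,dt}{\big(\int_0^LF^6\,dt\big)^{1/3}} .
\end{equation}
As $L\to\infty$ this increases to $Y(S^3)$, as observed by Kobayashi \cite{Kob} and Schoen \cite{Sch89}. So topology alone gives no improvement, and a better bound has to involve the size of the loop.

\begin{question}\label{q1}
Is there a conformally invariant length for loops, equal to $L$ for the generator of $\pi_1(H_{L,\rho})$, such that Hopf manifolds maximize the Yamabe constant among all conformal classes with a loop of that length?
\end{question}

When the fundamental group is large, one also expects that its loops cannot be too short on average. For conformally flat metrics this is a theorem of Schoen and Yau \cite{SY}. If such a metric has $Y\ge 0$, then $M$ is the quotient of a domain in $S^3$ by a Kleinian group whose limit set has dimension at most $1/2$. Nayatani \cite{Nay} proved that the value $1/2$ occurs precisely when $Y=0$. The dimension is also the rate at which the translation lengths of the group proliferate. In this form the statement makes no reference to a limit set.

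\begin{question}\label{q2}
Does the bound $1/2$ persist without conformal flatness? If so, does equality force conformal flatness?
\end{question}

We have not seen these questions stated in this form, and we know of no earlier answer outside the conformally flat case. We answer both affirmatively.

\subsection{Scalar Curvature and the Size of Loops} Three lines of earlier work guide the choice of length.

\begin{itemize}
\item[(i)] {\bf Conformal norms}: In dimension three, the $L^3$ norm of a 1-form is conformally invariant. Reznikov \cite{Rez} related the resulting norm on $H^1$ to the Yamabe constant of certain aspherical manifolds. Bangert and Katz \cite{BK} used it in conformal systolic inequalities.

\item[(ii)] {\bf Circle valued maps}: Stern \cite{Ste} applied the Gauss-Bonnet theorem to the fibers of a harmonic map to $S^1$. He obtained sharp bounds for the Thurston norm, and for the homological 2-systole under positive scalar curvature.

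\item[(iii)] {\bf Entropy}: Agol-Storm-Thurston \cite{AST} conjectured that $R\ge-6$ bounds the volume entropy of a metric on a closed hyperbolic 3-manifold by $2$. Kazaras-Song-Xu \cite{KSX} disproved this. Their examples show that a lower scalar curvature bound does not prevent shortcuts along thin tubes.
\end{itemize}

A capacity is insensitive to thin tubes. We compute it on a cyclic cover, so that homologically trivial loops are measured as well.

\begin{defn}
Let $\gamma\in\pi_1(M)$ have infinite order, and let $M_\gamma=\wM/\la\gamma\ra$. Set
\[
\capa(\gamma)=\inf\left\{\int_{M_\gamma}|\omega|^3\,dv:\ \omega \text{ is a smooth, closed, compactly supported 1-form},\ \int_\gamma\omega=1\right\}.
\]
The \emph{conformal length} of $\gamma$ is $\ell(\gamma)=\sqrt{4\pi/\capa(\gamma)}$. The \emph{conformal entropy} of $[g]$ is
\[
h(M,[g])=\inf\Big\{t>0:\ \sum_{[\gamma]}e^{-t\ell(\gamma)}<\infty\Big\},
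\]
where the sum runs over conjugacy classes of elements of infinite order.
\end{defn}

Both quantities depend only on $[g]$. Under the hypotheses of our theorems, $0<\ell(\gamma)<\infty$. For the Kleinian manifolds of Schoen and Yau, $\ell$ is the hyperbolic translation length and $h$ is the dimension of the limit set (Lemma \ref{lem:klein}).

\subsection{Main Results} Our first theorem answers Question \ref{q1}.

\begin{thm}\label{A}
Suppose that $Y(M,[g])>0$ and that $\gamma\in\pi_1(M)$ has infinite order. Then
\[
Y(M,[g])\le\cY(\ell(\gamma)).
\]
Equality holds if and only if $(M,g)$ is conformal to a Hopf manifold and $\gamma$ generates $\pi_1(M)$.
\end{thm}

This can be read as a sharp Margulis lemma. In particular, it measures how far a conformal class must degenerate for its Yamabe constant to approach that of the sphere.

\begin{cor}\label{cor:margulis}
In the setting of Theorem \ref{A}, we have $\ell(\gamma)\ge\frac1{4\pi}\big(\frac12Y(M,[g])\big)^{3/2}$. If $Y(M,[g])\ge(1-\eps)Y(S^3)$ with $0<\eps\le\frac12$, then $\ell(\gamma)\ge2\log(1/\eps)-1$.
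\end{cor}

Our second theorem answers Question \ref{q2}.

\begin{thm}\label{B}
Suppose that $Y(M,[g])\ge0$ and that $\pi_1(M)$ is not virtually abelian. Then
\[
h(M,[g])\le\tfrac12 .
\]
Equality holds if and only if $g$ is locally conformally flat and $Y(M,[g])=0$.
\end{thm}

Conformal lengths are distorted in a controlled way by quasiconformal maps. This gives an explicit obstruction to non-negative scalar curvature. For two metrics on $M$, let $\lambda_1\le\lambda_2\le\lambda_3$ be the singular values of the identity $(M,g_0)\to(M,g)$. Its outer dilatation is $Q=\sup_M\lambda_3^2/(\lambda_1\lambda_2)$.

\begin{cor}\label{cor:qc}
Let $\Gamma$ be a non-elementary, convex cocompact group of orientation preserving conformal maps of $S^3$, with limit set of dimension $d$. Assume that its domain of discontinuity $\Omega$ is connected and simply connected, and that $\Gamma$ acts freely there. Let $[g_0]$ be the induced conformal class on $M=\Omega/\Gamma$. Then every metric $g$ on $M$ with $Q<4d^2$ has negative Yamabe constant.
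\end{cor}

\begin{rem}
Let $\operatorname{Mod}(\gamma)$ be the classical conformal modulus of the family of loops in $M$ freely homotopic to $\gamma$. If $\omega$ is as in the definition of $\capa(\gamma)$, then the $\ell^3$ norm of $|\omega|$ over the sheets of $M_\gamma\to M$ is an admissible density. Hence $\operatorname{Mod}(\gamma)\le\capa(\gamma)$, and the inequalities of both theorems also hold with $\sqrt{4\pi/\operatorname{Mod}(\gamma)}$ in place of $\ell(\gamma)$.
\end{rem}

\subsection{Sketch of Proof} Bray and Neves \cite{BN} bounded the Yamabe constant by transplanting the minimizer of a model space along inverse mean curvature flow. Mazurowski and Yao transplanted it along the level sets of a harmonic function \cite{MY23}, and used this to turn a nearly sharp Sobolev inequality into geometric estimates \cite{MY24}. We use this technique with the conformally invariant 3-Laplacian.

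Let $\tau\colon M_\gamma\to\R/\ell\Z$ be the 3-harmonic map which realizes the capacity, where $\ell=\ell(\gamma)$. Suppose for a moment that $\tau$ has no critical points and that its fibers are compact. In the metric $|d\tau|^2g$, the fibers are then equidistant minimal surfaces of area $4\pi$. By the Gauss-Bonnet theorem, a function of $\tau$ has no more energy than it has on the Hopf manifold. The next proposition is the rigorous version. We write $A^\circ$ for the trace-free second fundamental form of the fibers, and we set it to zero where $d\tau=0$.

\begin{prop}\label{C}
Suppose that $R\ge0$, that $\pi_1(M)$ is virtually free, and that $\gamma$ has infinite order. There is a $C^1$ map $\tau\colon M_\gamma\to\R/\ell\Z$ with $\int_\gamma d\tau=\ell$ such that $\psi=|d\tau|^{1/2}$ is bounded, lies in $H^1_{\mathrm{loc}}$, and has the following properties.
\begin{itemize}
\item[(i)] $\int\la\eta,\psi^2d\tau\ra\,dv=4\pi\int_\gamma\eta$ for all closed, compactly supported 1-forms $\eta$.
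\item[(ii)] $\int F(\tau)\psi^6\,dv=4\pi\int_0^\ell F\,dt$ for all smooth $F\colon\R/\ell\Z\to\R$.
\item[(iii)] For all such $F$,
\[
E\big(F(\tau)\psi\big)+\int F(\tau)^2\psi^2|A^\circ|^2\,dv\le4\pi\int_0^\ell8(F')^2+2F^2\,dt .
\]
\end{itemize}
\end{prop}

The proof uses Stern's identity \cite{Ste}, in the spirit of its $p$-harmonic versions \cite{AMMO}. The cover $M_\gamma$ usually has infinitely many ends. We exhaust it by domains bounded by minimal spheres, which contribute no boundary terms. Theorem \ref{A} follows by pushing $F(\tau)\psi$ forward to $M$.

For Theorem \ref{B}, we compare $\psi$ with positive solutions of the conformal Laplacian $\cL=-8\Delta+R$. On the cylinder these grow like $e^{t/2}$. Proposition \ref{C} shows that in general they grow no faster, and this bounds the Green's function $G$ of $\cL$ on $\wM$ from below.

\begin{prop}\label{D}
Suppose that $R\ge0$, and that $\pi_1(M)$ is virtually free but not virtually cyclic. There are finitely many points $p_i\in\wM$ and constants $C$ and $b\in(0,1]$ such that each conjugacy class of infinite order contains an element $\gamma$ with
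\[
e^{-b\,\ell(\gamma)/2}\le C\,G(p_i,\gamma p_i)\quad\text{for some }i .
\]
If $g$ is not locally conformally flat, then one can take $b<1$.
\end{prop}

Since $G^a$ is summable over the group for each $a>1$, we obtain $h\le b/2$.

\subsection{Organization} Section \ref{sec:covers} describes the cyclic covers. Section \ref{sec:level} proves Proposition \ref{C}. Section \ref{sec:yamabe} proves Theorem \ref{A} and Corollary \ref{cor:margulis}. Section \ref{sec:growth} proves Proposition \ref{D}, Theorem \ref{B} and Corollary \ref{cor:qc}.

\section{Minimal spheres and cyclic covers}\label{sec:covers}

If $Y(M,[g])\ge0$, then $M$ carries either a flat metric or a metric of positive scalar curvature \cite{KW}. In the second case $M$ is a connected sum of spherical space forms and copies of $S^2\times S^1$ \cite{Per}. So under the hypotheses of either theorem, $\Gamma=\pi_1(M)$ is infinite and virtually free, and we assume this from now on. Constants $c,C>0$ may depend on $(M,g)$ but not on $\gamma$, unless we say otherwise.

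Meeks and Yau \cite[Theorem 7]{MeY} proved that $\pi_2(M)$ is generated as a $\Gamma$-module by finitely many minimal spheres with the following properties. Each is embedded or double covers an embedded projective plane, and any two have equal or disjoint images. Their lifts form a $\Gamma$-invariant family $\cS$ of disjoint embedded minimal spheres in $\wM$. This family has finitely many orbits and generates $H_2(\wM)$. We call the closures of the complementary components \emph{pieces}.

\begin{lem}
Each piece is compact and simply connected.
\end{lem}

\begin{proof}
Every sphere in $\cS$ separates $\wM$, so each piece $P$ is simply connected. Let $\widehat P$ be obtained by capping off $\partial P$ with balls. The inclusion $P\to\widehat P$ is onto on $H_2$. It extends to a map $\wM\to\widehat P$ sending each component of $\wM\setminus P$ into the corresponding ball. This map kills every sphere in $\cS$, so $H_2(\widehat P)=0$.

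If $P$ were not compact, then $\widehat P$ would be contractible. The stabilizer of $P$ in a free subgroup of finite index in $\Gamma$ acts freely and cocompactly on $\widehat P$. A free group would then be the fundamental group of a closed aspherical 3-manifold, which is impossible.
\end{proof}

Thus the graph dual to $\cS$ is a locally finite tree on which $\Gamma$ acts properly and cocompactly. An element $\gamma$ of infinite order translates an axis in this tree by some number $n=n(\gamma)\ge1$ of edges. We list the spheres crossed by the axis in order as $S_k$, $k\in\Z$, so that $\gamma S_k=S_{k+n}$. Each $S_k$ projects to an embedded sphere in $M_\gamma$. Let $\eta_k$ be a closed 1-form supported in a collar of this sphere, with $\int_\gamma\eta_k=1$ and $|\eta_k|\le C$.

Fix $r>\operatorname{diam}M$ which also exceeds the diameter of every piece by $2$. For $S\in\cS$, let $U(S)\subset U'(S)$ be the open neighborhoods of $S$ in $\wM$ of radii $r$ and $r+1$. They are connected and project onto $M$. The sets $U'(S)$ have bounded overlap, so for any function $\phi\ge0$ on $M_\gamma$,
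\begin{equation}\label{eq:overlap}
\sum_{k=1}^n\int_{U'(S_k)}\phi\,dv\le C\int_{M_\gamma}\phi\,dv .
\end{equation}
Here and below we use the same notation for objects on $M_\gamma$ and their lifts.

\begin{lem}\label{lem:length}
We have $0<\ell(\gamma)\le Cn(\gamma)$.
\end{lem}

\begin{proof}
The form $\eta_0$ shows that $\capa(\gamma)<\infty$. Let $\omega$ be closed with period $1$, and write $\omega=d\phi$ on $\wM$. Choose $x_k\in S_k$ with $x_{k+n}=\gamma x_k$, and let $m_k$ be the mean of $\phi$ on the unit ball about $x_k$. The Poincar\'e inequality, H\"older's inequality and \eqref{eq:overlap} give
\[
1=\sum_{k=1}^n(m_{k+1}-m_k)\le C\sum_{k=1}^n\|\omega\|_{L^3(U(S_k))}\le Cn^{2/3}\|\omega\|_{L^3(M_\gamma)} .
\]
Hence $\capa(\gamma)\ge cn^{-2}$.
\end{proof}

Let $N_j\subset M_\gamma$ be the image of the union of all pieces within $j$ edges of the axis. These compact domains exhaust $M_\gamma$. The boundary $\partial N_j$ is a finite, possibly empty, union of minimal spheres. Each component of $M_\gamma\setminus N_j$ is attached along exactly one of them. Capping off $\partial N_j$ with balls gives a closed orientable manifold $\widehat N_j$ with fundamental group $\la\gamma\ra$. In particular, $H_2(\widehat N_j)\cong\Z$.

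\section{A level set inequality}\label{sec:level}

In this section $R\ge0$, and $\gamma$ is fixed. We first construct $\tau$, together with smooth approximations whose fibers are closed and connected.

Let $\mathcal V$ be the $L^3$ closure of the set of smooth, closed, compactly supported 1-forms on $M_\gamma$ with period $\ell$. The infimum of $\int|\omega|^3$ over $\mathcal V$ is $\ell^3\capa(\gamma)=4\pi\ell$. By uniform convexity there is a unique minimizer, and every minimizing sequence converges to it in $L^3$. Write it as $d\tau$, where $\tau\colon M_\gamma\to\R/\ell\Z$.

Choose $\eps_j\downarrow0$ with $\eps_j^3\operatorname{Vol}(N_j)\to0$. Let $\tau_j$ minimize
\[
\int_{N_j}\big(|df|^2+\eps_j^2\big)^{3/2}\,dv
\]
among $W^{1,3}$ maps $f\colon N_j\to\R/\ell\Z$ which have period $\ell$ and are constant on each boundary sphere. The constants are free to vary. Then
\begin{equation}\label{eq:pde}
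\dv(w_j\nabla\tau_j)=0,\qquad w_j=\big(|d\tau_j|^2+\eps_j^2\big)^{1/2},
\end{equation}
and $w_j\nabla\tau_j$ has zero flux through each boundary sphere. By \cite{Lie} and Schauder theory, $\tau_j$ is smooth up to the boundary.

Extend $\tau_j$ by constants to $M_\gamma$, so that $d\tau_j\in\mathcal V$. Each smooth, compactly supported form in $\mathcal V$ gives a competitor on $N_j$ for all large $j$. Hence $d\tau_j$ is a minimizing sequence, and $d\tau_j\to d\tau$ in $L^3(M_\gamma)$.

The interior $C^{1,\alpha}$ estimates of DiBenedetto \cite{DiB} and Tolksdorf \cite{Tol} for \eqref{eq:pde} depend only on a local $L^3$ bound for the gradient, and are uniform in $\eps_j\in[0,1]$. After adding constants, we therefore have $\tau_j\to\tau$ in $C^1_{\mathrm{loc}}$. The convergence is smooth on $\{d\tau\ne0\}$, where the equations are locally uniformly elliptic. Since $\wM$ has bounded geometry and $d\tau\in L^3$, the same estimates show that $d\tau$ is bounded.

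\begin{lem}\label{lem:connected}
For almost every $t$, the fiber $\Sigma_t=\{x\in N_j:\tau_j(x)=t\}$ is a smooth, closed, connected surface.
\end{lem}

\begin{proof}
Let $t$ be a regular value which is not one of the boundary values, and co-orient $\Sigma_t$ by $\nabla\tau_j$. The field $w_j\nabla\tau_j$ is divergence free and has zero flux through each boundary sphere. So its flux through a closed oriented surface depends only on the class of the surface in $H_2(\widehat N_j)\cong\Z$. The class of $\Sigma_t$ is a generator, because $\Sigma_t$ meets $\gamma$ algebraically once. Each component of $\Sigma_t$ has positive flux, and hence represents a positive multiple of this generator. There can be only one component.
\end{proof}

For the next lemma, fix $j$ and write $f=\tau_j$ and $v=|\nabla f|$. Regard
\[
\theta=\frac{v^2}{v^2+\eps_j^2},\qquad\kappa=\sqrt{1-\tfrac14(1-\theta)^2}
\]
as functions of $v$.

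\begin{lem}\label{lem:stern}
For each smooth $F\colon\R/\ell\Z\to\R$, writing $F$ for $F(f)$, we have
\begin{equation}\label{eq:approx}
\int_{N_j\cap\{v>0\}}F^2\Big(\frac{2\kappa^2|\nabla v|^2}{v}+Rv+v|A^\circ|^2\Big)+4(1+\theta)FF'\la\nabla v,\nabla f\ra\,dv_g\le8\pi\int_0^\ell F^2\,dt .
\end{equation}
\end{lem}

\begin{proof}
On $\{v>0\}$ put $\nu=\nabla f/v$ and $v_\nu=\la\nabla v,\nu\ra$. Let $A$, $H=\dv\nu$ and $K$ be the second fundamental form, mean curvature and Gauss curvature of the fibers. Equation \eqref{eq:pde} reads $\Delta f=-\theta v_\nu$, or equivalently $Hv=-(1+\theta)v_\nu$. Since $v\nabla_\nu\nu=\nabla^\Sigma v$ is the tangential part of $\nabla v$, the field
\[
X=v(\nabla_\nu\nu-H\nu)
\]
equals $\nabla v+\theta v_\nu\nu$. It is bounded, and
\begin{equation}\label{eq:X}
\la X,\nabla v\ra\ge0,\qquad\la X,\nabla f\ra=(1+\theta)\la\nabla v,\nabla f\ra .
\end{equation}
Along $\partial N_j\cap\{v>0\}$ the fibers are minimal with normal $\nu$, so $X$ is tangent to the boundary.

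The standard identity $\dv(\nabla_\nu\nu-H\nu)=\Ric(\nu,\nu)+|A|^2-H^2$ gives
\[
\dv X=v\big(\Ric(\nu,\nu)+|A^\circ|^2\big)+\frac{|\nabla^\Sigma v|^2}{v}+\frac{1-\theta^2}{2}\,\frac{v_\nu^2}{v}.
\]
In particular $\dv X\ge-Cv$. Now insert the Gauss equation $2\Ric(\nu,\nu)=R-2K+\frac12H^2-|A^\circ|^2$. Since $\frac12(1+\theta)^2+1-\theta^2=2\kappa^2\le2$, we find
\begin{equation}\label{eq:div}
2\dv X\ge v\big(R-2K+|A^\circ|^2\big)+\frac{2\kappa^2|\nabla v|^2}{v}.
\end{equation}

We deal with the critical set by a cut-off, as in \cite{AMO}. Let $\chi$ be a smooth, non-decreasing function which vanishes near $0$ and equals $1$ on $[1,\infty)$. Apply the divergence theorem to $\chi(v/\delta)F^2X$. There is no boundary term, and the term containing $\chi'$ is non-negative by \eqref{eq:X}. Thus
\[
\int_{N_j}\chi(v/\delta)\big(F^2\dv X+2FF'\la X,\nabla f\ra\big)\,dv_g\le0 .
\]
The expression in parentheses is bounded below. By monotone convergence, it is integrable on $\{v>0\}$ and has non-positive integral. The coarea formula and Sard's theorem give
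\[
\int_{\{v>0\}}F^2\dv X\,dv_g=\int_0^\ell F(t)^2\int_{\Sigma_t}\frac{\dv X}{v}\,da\,dt .
\]
For almost every $t$, Lemma \ref{lem:connected} and the Gauss-Bonnet theorem show that $\int_{\Sigma_t}2K\,da\le8\pi$. Combining this with \eqref{eq:div} and \eqref{eq:X} yields \eqref{eq:approx}.
\end{proof}

We can now pass to the limit.

\begin{propC}
The function $\psi=|d\tau|^{1/2}$ is bounded and lies in $H^1_{\mathrm{loc}}$. For all closed, compactly supported $\eta$ and all smooth $F\colon\R/\ell\Z\to\R$,
\begin{gather*}
\textup{(i)}\ \int\la\eta,\psi^2d\tau\ra\,dv=4\pi\int_\gamma\eta,\qquad\qquad\textup{(ii)}\ \int F(\tau)\psi^6\,dv=4\pi\int_0^\ell F\,dt,\\
\textup{(iii)}\ E\big(F(\tau)\psi\big)+\int F(\tau)^2\psi^2|A^\circ|^2\,dv\le4\pi\int_0^\ell8(F')^2+2F^2\,dt .
\end{gather*}
\end{propC}

\begin{proof}
The form $\eta-\ell^{-1}(\int_\gamma\eta)\,d\tau$ is tangent to the affine space $\mathcal V$. So it pairs to zero with $|d\tau|\,d\tau$, and (i) follows from $\int|d\tau|^3=4\pi\ell$. Next apply (i) to $\eta=F(\tau_j)\,d\tau_j$, which has period $\int_0^\ell F$ and converges in $L^3$ to $F(\tau)\,d\tau$. This gives (ii).

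For (iii), let $v_j$, $\theta_j$ and $\kappa_j$ be the functions of Lemma \ref{lem:stern}, and define on $N_j$
\[
\psi_j=\int_0^{v_j}\frac{\kappa_j(s)}{2\sqrt s}\,ds .
\]
Since $0\le1-\kappa_j(s)\le\eps_j^4/(s^2+\eps_j^2)^2$, we have $|\psi_j-\sqrt{v_j}|\le C\sqrt{\eps_j}$. Hence $\psi_j\to\psi$ locally uniformly. On $\{v_j>0\}$ we have $8|\nabla\psi_j|^2=2\kappa_j^2|\nabla v_j|^2/v_j$. Take $F=1$ in \eqref{eq:approx} and use $R\ge0$. Applying the resulting bound to the Lipschitz functions $(\psi_j-\delta)_+$, we see that $\psi_j\in H^1(N_j)$ and $\int|\nabla\psi_j|^2\le\pi\ell$. It follows that $\psi\in H^1_{\mathrm{loc}}$, and that $\nabla\psi_j$, extended by zero, converges weakly to $\nabla\psi$ in $L^2(M_\gamma)$.

The last term on the left of \eqref{eq:approx} equals $\int\la Z_j,\nabla\psi_j\ra$, where
\[
Z_j=\frac{8(1+\theta_j)}{\kappa_j}\,(FF')(\tau_j)\sqrt{v_j}\,\nabla\tau_j .
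\]
At points where $d\tau\ne0$, both $\theta_j$ and $\kappa_j$ tend to $1$. So $Z_j\to16(FF')(\tau)\psi\nabla\tau$ pointwise. Also $|Z_j|^2$ is bounded by a fixed multiple of $v_j^3$, which converges in $L^1$. Hence $Z_j$ converges strongly in $L^2$, and this term passes to the limit.

The other terms are non-negative. We use weak lower semicontinuity for the gradient term and Fatou's lemma for the remaining two. The result is
\[
\int F^2\big(8|\nabla\psi|^2+R\psi^2+\psi^2|A^\circ|^2\big)+16FF'\psi\la\nabla\tau,\nabla\psi\ra\,dv\le8\pi\int_0^\ell F^2\,dt .
\]
Adding the identity $8\int F'(\tau)^2\psi^6\,dv=4\pi\int_0^\ell8(F')^2\,dt$ from (ii) completes the square and proves (iii).
\end{proof}

The following observation will be used in both equality cases.

\begin{lem}\label{lem:product}
Let $\tau$ be a smooth 3-harmonic function without critical points whose level sets are umbilic, and let $\psi=|d\tau|^{1/2}$. Then $\hat g=\psi^4g$ is locally a product $d\tau^2+g_\Sigma$. If $K$ is the curvature of $g_\Sigma$, then
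\begin{equation}\label{eq:product}
\cL\big(F(\tau)\psi\big)=\psi^5\big(-8F''+2KF\big).
\end{equation}
\end{lem}

\begin{proof}
Both hypotheses are conformally invariant. In the metric $\hat g$ we have $|d\tau|=1$, so $\tau$ is harmonic and its level sets are minimal. Being umbilic, they are totally geodesic. Thus $d\tau$ is parallel. The formula is the conformal covariance of $\cL$.
\end{proof}

\section{Bounding the Yamabe constant}\label{sec:yamabe}

We begin by computing $\ell$ in the conformally flat case.

\begin{lem}\label{lem:klein}
The generator of $\pi_1(H_{L,\rho})$ has conformal length $L$. Let $M=\Omega/\Gamma$ be as in Corollary \ref{cor:qc}, with its conformally flat structure, and let $L(\gamma)$ denote translation length in $\mathbb H^4$. Then $\ell(\gamma)\le L(\gamma)$ and $h\ge d$. If $d<1$, then $\ell(\gamma)=L(\gamma)$ and $h=d$.
\end{lem}

\begin{proof}
A closed form $\omega$ of period $1$ on $H_{L,\rho}$ is cohomologous to $dt/L$. So $\int\la\omega,dt\ra=4\pi$, and H\"older's inequality gives $\int|\omega|^3\ge4\pi/L^2$. Equality holds for $dt/L$.

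In the second case an element $\gamma$ of infinite order is loxodromic. Thus $M_\gamma$ is conformal to $H_{L,\rho}\setminus\Lambda'$, where $L=L(\gamma)$ and $\Lambda'$ is a compact set of dimension at most $d$. Compactly supported forms on $M_\gamma$ extend by zero, so $\capa(\gamma)\ge4\pi/L^2$.

If $d<1$, then $t(\Lambda')$ is a compact null set in $\R/L\Z$. For each $\eps>0$ we can choose a smooth function $\chi$ vanishing near this set, with $\int\chi=1$ and $0\le\chi\le(1+\eps)/L$. The form $\chi(t)\,dt$ shows that $\capa(\gamma)\le4\pi(1+\eps)^2/L^2$.

Finally, for a non-elementary convex cocompact group the series $\sum_{[\gamma]}e^{-tL(\gamma)}$ has critical exponent $d$ \cite{Sul,CK}. This gives the statements about $h$.
\end{proof}

\begin{thmA}
Suppose that $Y(M,[g])>0$ and that $\gamma\in\pi_1(M)$ has infinite order. Then $Y(M,[g])\le\cY(\ell(\gamma))$. Equality holds if and only if $(M,g)$ is conformal to a Hopf manifold and $\gamma$ generates $\pi_1(M)$.
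\end{thmA}

\begin{proof}
Write $Y=Y(M,[g])$, and choose the metric in the conformal class so that $R>0$. We first push functions forward, as in Aubin's lemma on coverings (see \cite{AN}). For $u\in H^1(M_\gamma)$, let $\bar u=(\sum u^2)^{1/2}$ on $M$, with the sum taken over the sheets. Then $|\nabla\bar u|^2\le\sum|\nabla u|^2$ and $\bar u^6\ge\sum u^6$. Hence
\begin{equation}\label{eq:push}
Y\|u\|_{L^6(M_\gamma)}^2\le Y\|\bar u\|_{L^6(M)}^2\le E(\bar u)\le E(u).
\end{equation}

Let $F$ be a smooth positive minimizer in \eqref{eq:model} for $L=\ell$, and put $u=F(\tau)\psi$. Since $R>0$, Proposition \ref{C} shows that $u\in H^1(M_\gamma)$ and
\begin{equation}\label{eq:chain}
E(u)+\int u^2|A^\circ|^2\,dv\le4\pi\int_0^\ell8(F')^2+2F^2\,dt=\cY(\ell)\,\|u\|_{L^6}^2 .
\end{equation}
Together with \eqref{eq:push}, this proves the inequality.

Suppose that $Y=\cY(\ell)$, so that equality holds throughout \eqref{eq:push} and \eqref{eq:chain}. Then $u$ minimizes the Yamabe quotient on $H^1(M_\gamma)$, and so $\cL u=\lambda u^5$ for a constant $\lambda$. As $u$ is continuous, non-negative and not identically zero, it is smooth and positive. The equality $\bar u^6=\sum u^6$ now forces the covering to have one sheet. Thus $M=M_\gamma$.

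Moreover $\psi>0$, so $\tau$ is smooth, and $A^\circ=0$ by \eqref{eq:chain}. Lemma \ref{lem:product} applies and gives $-8F''+2KF=\lambda F^5$. So $K$ is a function of $\tau$. It is also independent of $\tau$, because $\hat g$ is locally a product. Hence $K$ is constant. By \eqref{eq:product} and Proposition \ref{C}(ii), we have $E(u)=4\pi\int_0^\ell8(F')^2+2KF^2\,dt$. Comparison with \eqref{eq:chain} gives $K=1$. Therefore $(\wM,\hat g)$ is the unit cylinder, and $\gamma$ is an orientation preserving isometry which increases $\tau$ by $\ell$. That is, $(M,\hat g)$ is a Hopf manifold.

The converse follows from Lemma \ref{lem:klein} and the equality $Y(H_{L,\rho})=\cY(L)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:margulis}]
Taking $F=1$ in \eqref{eq:model} gives $\cY(\ell)\le2(4\pi\ell)^{2/3}$, which is the first claim. When $\eps\le\frac12$ it implies $\ell\ge\frac\pi2(\frac32)^{3/2}>2$.

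Next let $a=\ell/2$, and take for $F$ the periodic extension of $\sech^{1/2}t$ from $[-a,a]$. On this interval $-8F''+2F=6F^5$ and $J=\int F^6\le\pi/2$. Integrating by parts,
\[
\cY(\ell)\le(4\pi)^{2/3}\,\frac{6J-8\sech a\tanh a}{J^{1/3}}\le Y(S^3)\Big(1-\frac8{3\pi}\sech a\tanh a\Big).
\]
Thus $\eps\ge\frac8{3\pi}\tanh(1)\,e^{-a}\ge e^{-1/2-a}$.
\end{proof}

\section{Growth of the conformal length spectrum}\label{sec:growth}

In this section $R\ge0$, and $\Gamma$ is virtually free but not virtually cyclic. Then $\Gamma$ is non-amenable, so the bottom $\lambda_0$ of the spectrum of $-\Delta$ on $\wM$ is positive \cite{Bro}. Hence $\cL$ has a minimal positive Green's function $G$ on $\wM$. It is the increasing limit of the Dirichlet Green's functions $G_W$ of smooth bounded domains $W$.

The first lemma is the counterpart of the growth bound for the Green metric of a random walk \cite{BHM}.

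\begin{lem}\label{lem:sum}
For each $p\in\wM$ and $a>1$, we have $\sum_{\gamma\ne1}G(p,\gamma p)^a<\infty$.
\end{lem}

\begin{proof}
Let $m=\min\{G_W(p,\cdot),1\}$. Since $R\ge0$, the flux of $G_W(p,\cdot)$ through each regular level set is at most $1/8$. By the coarea formula,
\[
\lambda_0\int_Wm^a\,dv\le\int_W|\nabla m^{a/2}|^2\,dv\le\frac{a^2}{32}\int_0^1t^{a-2}\,dt .
\]
Letting $W$ exhaust $\wM$, we see that $\min\{G(p,\cdot),1\}^a$ is integrable. Now apply Harnack's inequality on disjoint balls of a fixed radius about the points $\gamma p$.
\end{proof}

Choose representatives $S^i$ for the orbits of $\cS$, and points $p_i\in S^i$. Every element of infinite order has a conjugate whose axis crosses some $S^i$. From now on $\gamma$ is such a conjugate, and we write $S=S^i$ and $p=p_i$.

\begin{lem}\label{lem:xi}
There is a smooth closed 1-form $\xi$ on $M_\gamma$, with all derivatives bounded independently of $\gamma$, such that
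\[
q:=R-8\big(\dv\xi+|\xi|^2\big)\ge0,\qquad s:=\int_\gamma\xi\ge-\log\big(CG(p,\gamma p)\big).
\]
\end{lem}

\begin{proof}
By Harnack's inequality, a subsequence of $G(\cdot,\gamma^mp)/G(p,\gamma^mp)$ converges as $m\to\infty$ to a positive solution of $\cL\varphi=0$ on $\wM$. All derivatives of $d\log\varphi$ are bounded in terms of $(M,g)$. We claim that
\begin{equation}\label{eq:ancona}
\varphi(\gamma^kp)\le CG(p,\gamma p)\,\varphi(\gamma^{k+1}p)\qquad\text{for all }k\ge0 .
\end{equation}
This is an elementary case of Ancona's inequality \cite{Anc}. Put $S'=\gamma^{k+1}S$, $p'=\gamma^{k+1}p$ and $y=\gamma^mp$, with $m$ large. Then $S'$ separates $\gamma^kp$ from $y$, and $y$ is far from $S'$. On $S'$ we have $G(\cdot,y)\le CG(p',y)$ by Harnack's inequality, and also $G(\cdot,p')\ge c$. Therefore
\[
G_W(\cdot,y)\le CG(p',y)\,G(\cdot,p')
\]
on $S'$, for every large domain $W$. By the maximum principle, the same holds in the part of $W$ separated from $y$ by $S'$. Evaluate at $\gamma^kp$, let $W$ exhaust $\wM$, and then let $m\to\infty$. This proves \eqref{eq:ancona}.

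Now consider the averages
\[
\xi_N=\frac1N\sum_{k=0}^{N-1}(\gamma^k)^*d\log\varphi .
\]
Each summand solves $8(\dv\xi+|\xi|^2)=R$. By convexity, $8(\dv\xi_N+|\xi_N|^2)\le R$. By \eqref{eq:ancona}, the integral of $\xi_N$ from $p$ to $\gamma p$ is at least $-\log(CG(p,\gamma p))$. Since $\gamma^*\xi_N-\xi_N=O(1/N)$, a subsequence converges smoothly on compact sets to a $\gamma$-invariant form $\xi$.
\end{proof}

Let $\tau$ and $\psi$ be given by Proposition \ref{C}, and define the non-negative function
\[
\cD=8\big|d\psi-\psi\xi+\tfrac12\psi\,d\tau\big|^2+q\psi^2+\psi^2|A^\circ|^2 .
\]
It vanishes on the cylinder, where $\psi=1$ and $\xi=\frac12d\tau$.

\begin{lem}\label{lem:defect}
We have $\int_{M_\gamma}\cD\,dv\le16\pi(\ell-2s)$.
\end{lem}

\begin{proof}
We first check that $\psi\in L^2$. The bottom of the spectrum of $M_\gamma$ is at least $\lambda_0$. Indeed, one can lift a compactly supported function to $\wM$ and cut it off slowly over many periods. Since $\psi\in L^6$ and $\nabla\psi\in L^2$, the functions $(\psi-\delta)_+$ lie in $H^1(M_\gamma)$. Hence $\lambda_0\int(\psi-\delta)_+^2\le\int|\nabla\psi|^2$, and we let $\delta\to0$.

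So $\psi\in H^1\cap L^\infty$, and $B=\psi^2d\tau$ lies in $L^1\cap L^\infty$. By Proposition \ref{C}(i), it is divergence free. Using cut-off functions, we get $\int\la d\zeta,B\ra=0$ whenever $\zeta\in H^1$ or $\zeta$ is bounded and Lipschitz. Truncating $\zeta$ and using dominated convergence extends this to all Lipschitz $\zeta$. Now write $\xi=s\eta_0+d\zeta$ with $\zeta$ Lipschitz. Then Proposition \ref{C}(i) gives
\[
\int\la\psi\xi,\psi\,d\tau\ra\,dv=4\pi s .
\]
Next take $\zeta=\log\max\{\psi/\delta,1\}\in H^1$ and let $\delta\to0$. Since $|d\psi|\psi^3$ is integrable, we get
\[
\int\la d\psi,\psi\,d\tau\ra\,dv=0 .
\]
Finally, $\xi$ and $\dv\xi$ are bounded, so we may integrate by parts to obtain
\[
\int8|d\psi-\psi\xi|^2+q\psi^2\,dv=E(\psi).
\]
Expand the square in $\cD$ and use Proposition \ref{C} with $F=1$. This gives
\[
\int\cD\,dv=E(\psi)+\int\psi^2|A^\circ|^2\,dv-32\pi s+2\int\psi^6\,dv\le8\pi\ell-32\pi s+8\pi\ell.\qedhere
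\]
\end{proof}

In particular $s\le\ell/2$. The last lemma shows that a definite amount is lost along each stretch of the axis, unless the metric is conformally flat.

\begin{lem}\label{lem:gap}
Suppose that $g$ is not locally conformally flat. For each $C_1$ there is a $c>0$ such that, for all $\gamma$ and $k$,
\[
\int_{U'(S_k)}|d\tau|^3\,dv\le C_1\quad\Longrightarrow\quad\int_{U(S_k)}\cD\,dv\ge c .
\]
\end{lem}

\begin{proof}
Otherwise there is a sequence of examples for which the first integral is at most $C_1$ and the second tends to zero. Lift them to $\wM$. After translating by $\Gamma$ and passing to a subsequence, we may assume that $S_k$ is one fixed sphere. Let $U=U(S_k)$, and denote the data by $\tau^m$, $\psi^m$ and $\xi^m$.

After adding constants and passing to a further subsequence, the interior estimates give $\tau^m\to\tau$ in $C^1(\overline U)$, where $\tau$ is 3-harmonic. Also $\xi^m\to\xi$ smoothly. Proposition \ref{C}(i) with $\eta=\eta_k$ shows that $4\pi\le C\int_U|d\tau^m|^2$. So $\tau$ is not constant on $U$.

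The functions $\psi^m$ converge uniformly to $\psi=|d\tau|^{1/2}$. The first term of $\cD$ shows that
\[
d\psi=\psi\big(\xi-\tfrac12d\tau\big)\quad\text{on }U .
\]
Thus $\psi$ is $C^1$ and $|d\psi|\le C\psi$. Since $U$ is connected and $\psi\not\equiv0$, it follows that $\psi>0$ on $U$. Hence $\tau^m\to\tau$ smoothly on compact subsets of $U$. The other two terms of $\cD$ now give $A^\circ=0$ and $q=0$ in the limit.

The function $\varphi=e^{\tau/2}\psi$ satisfies $d\log\varphi=\xi$, so $\cL\varphi=q\varphi=0$. By Lemma \ref{lem:product} this says that $K=1$. Therefore $\psi^4g$ is locally isometric to $S^2\times\R$ on $U$. Since $U$ projects onto $M$, the metric $g$ is locally conformally flat. This is a contradiction.
\end{proof}

\begin{propD}
There are constants $C$ and $b\in(0,1]$ such that each conjugacy class of infinite order contains an element $\gamma$ with $e^{-b\ell(\gamma)/2}\le CG(p_i,\gamma p_i)$ for some $i$. If $g$ is not locally conformally flat, then one can take $b<1$.
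\end{propD}

\begin{proof}
Lemma \ref{lem:xi} gives $e^{-s}\le CG(p,\gamma p)$, so it suffices to show that $2s\le b\ell$. For $b=1$ this follows from Lemma \ref{lem:defect}.

Suppose that $g$ is not locally conformally flat. By Lemma \ref{lem:length}, we have $\int|d\tau|^3=4\pi\ell\le Cn$. So by \eqref{eq:overlap} there is a constant $C_1$, independent of $\gamma$, such that the hypothesis of Lemma \ref{lem:gap} holds for at least half of the indices $k\in\{1,\dots,n\}$. Using \eqref{eq:overlap} and Lemma \ref{lem:length} once more, we obtain
\[
16\pi(\ell-2s)\ge\int_{M_\gamma}\cD\,dv\ge cn\ge c'\ell .
\]
Hence $2s\le b\ell$ for some $b\in(0,1)$ independent of $\gamma$.
\end{proof}

We are ready to prove the second main result.

\begin{thmB}
Suppose that $Y(M,[g])\ge0$ and that $\pi_1(M)$ is not virtually abelian. Then $h(M,[g])\le\frac12$. Equality holds if and only if $g$ is locally conformally flat and $Y(M,[g])=0$.
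\end{thmB}

\begin{proof}
Choose the metric in the conformal class so that $R\ge0$. For each $a>1$, Proposition \ref{D} and Lemma \ref{lem:sum} give
\[
\sum_{[\gamma]}e^{-ab\,\ell(\gamma)/2}\le C^a\sum_i\sum_{\gamma\ne1}G(p_i,\gamma p_i)^a<\infty .
\]
Thus $h\le b/2\le1/2$, and the inequality is strict unless $g$ is locally conformally flat.

The conformally flat case reduces to known results. By the Liouville theorem of Schoen and Yau \cite{SY}, completed in \cite{CL,LUY}, the developing map of $\wM$ is injective. So $M=\Omega/\Gamma$ for a Kleinian group $\Gamma$ with connected, simply connected domain of discontinuity $\Omega$. Its critical exponent is at most $1/2$, with equality if and only if $Y(M,[g])=0$ \cite{SY}, \cite[Corollary 3.4]{Nay}. Since $\Omega/\Gamma$ is compact and the exponent is less than $3/2$, the group is convex cocompact \cite{Ize}. The exponent is then the dimension $d$ of the limit set \cite{Sul}, and Lemma \ref{lem:klein} gives $h=d$.
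\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qc}]
For any 1-form $\omega$ we have $|\omega|_g^3\,dv_g\ge Q^{-1}|\omega|_{g_0}^3\,dv_{g_0}$. So conformal lengths for $g$ are at most $\sqrt Q$ times those for $g_0$. By Lemma \ref{lem:klein}, $h(M,[g])\ge d/\sqrt Q>1/2$. Theorem \ref{B} then shows that $Y(M,[g])<0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AST} I. Agol, P. Storm and W. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, J. Amer. Math. Soc. 20 (2007).

\bibitem{AMMO} V. Agostiniani, C. Mantegazza, L. Mazzieri and F. Oronzio, \emph{Riemannian Penrose inequality via nonlinear potential theory}, arXiv:2205.11642.

\bibitem{AMO} V. Agostiniani, L. Mazzieri and F. Oronzio, \emph{A Green's function proof of the positive mass theorem}, Comm. Math. Phys. 405 (2024).

\bibitem{AN} K. Akutagawa and A. Neves, \emph{3-manifolds with Yamabe invariant greater than that of $\mathbb{RP}^3$}, J. Differential Geom. 75 (2007).

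\bibitem{Anc} A. Ancona, \emph{Negatively curved manifolds, elliptic operators, and the Martin boundary}, Ann. of Math. 125 (1987).

\bibitem{Aub} T. Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. 55 (1976).

\bibitem{BK} V. Bangert and M. Katz, \emph{An optimal Loewner-type systolic inequality and harmonic one-forms of constant norm}, Comm. Anal. Geom. 12 (2004).

\bibitem{BHM} S. Blach\`ere, P. Ha\"issinsky and P. Mathieu, \emph{Asymptotic entropy and Green speed for random walks on countable groups}, Ann. Probab. 36 (2008).

\bibitem{BN} H. Bray and A. Neves, \emph{Classification of prime 3-manifolds with $\sigma$-invariant greater than $\mathbb{RP}^3$}, Ann. of Math. 159 (2004).

\bibitem{Bro} R. Brooks, \emph{The fundamental group and the spectrum of the Laplacian}, Comment. Math. Helv. 56 (1981).

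\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{CL} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024).

\bibitem{CK} M. Coornaert and G. Knieper, \emph{Growth of conjugacy classes in Gromov hyperbolic groups}, Geom. Funct. Anal. 12 (2002).

\bibitem{DiB} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983).

\bibitem{Ize} H. Izeki, \emph{Convex-cocompactness of Kleinian groups and conformally flat manifolds with positive scalar curvature}, Proc. Amer. Math. Soc. 130 (2002).

\bibitem{KSX} D. Kazaras, A. Song and K. Xu, \emph{Scalar curvature and volume entropy of hyperbolic 3-manifolds}, preprint (2023).

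\bibitem{KW} J. Kazdan and F. Warner, \emph{Prescribing curvatures}, Proc. Sympos. Pure Math. 27, Part 2 (1975).

\bibitem{Kob} O. Kobayashi, \emph{Scalar curvature of a metric with unit volume}, Math. Ann. 279 (1987).

\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, \emph{Positive scalar curvature on noncompact manifolds and the Liouville theorem}, arXiv:2009.12618.

\bibitem{Lie} G. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. 12 (1988).

\bibitem{Lor} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness}, arXiv:2610.18793.

\bibitem{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e-Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.

\bibitem{MY23} L. Mazurowski and X. Yao, \emph{The Yamabe invariant of $\mathbb{RP}^3$ via harmonic functions}, preprint (2023).

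\bibitem{MY24} L. Mazurowski and X. Yao, \emph{On the stability of the Yamabe invariant of $S^3$}, arXiv:2402.00815.

\bibitem{MeY} W. Meeks and S.-T. Yau, \emph{Topology of three dimensional manifolds and the embedding problems in minimal surface theory}, Ann. of Math. 112 (1980).

\bibitem{Nay} S. Nayatani, \emph{Patterson-Sullivan measure and conformally flat metrics}, Math. Z. 225 (1997).

\bibitem{Per} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem{Rez} A. Reznikov, \emph{Yamabe spectra}, arXiv:dg-ga/9411002.

\bibitem{Sch84} R. Schoen, \emph{Conformal deformation of a Riemannian metric to constant scalar curvature}, J. Differential Geom. 20 (1984).

\bibitem{Sch89} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365 (1989).

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988).

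\bibitem{Ste} D. Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. 122 (2022).

\bibitem{Sul} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).

\bibitem{Tol} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984).

\end{thebibliography}

\end{document}
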